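\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}[section]
\def\cJ{\mathcal{J}}
\def\QQ{\mathbb{Q}}
\def\mm{\mathfrak{m}}
\def\gt{\mathfrak{t}}
\def\wt{\mathrm{wt}}
\def\Aut{\mathrm{Aut}}
\def\qedclaim{\hfill$\triangle$\smallskip}

\title{Exact enumeration of graphs of fixed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every surface, orientable or not, the exponential
generating function of the labelled graphs that embed in it satisfies an
algebraic differential equation. An exact description of this series was
previously available only for the sphere.

It follows that the number of such graphs with $n$ vertices obeys a
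non-linear recurrence and can be computed with $O(n^2)$ arithmetic
operations, where only the implied constant depends on the surface. The
same results hold for connected and 2-connected graphs, and for every
minor-closed class that excludes a planar graph.
\end{abstract}

\section{Introduction and statement of main results}

The generating function of labelled planar graphs is known exactly.
Building on \cite{BGW}, Gim\'enez and Noy \cite{GN} described it by explicit
functional and differential equations, and derived from them the asymptotic
number of planar graphs. The underlying decomposition also gives
polynomial-time algorithms for counting and sampling \cite{BGK,Fusy}.

Let $S$ be a closed surface, and let $a_n^S$ be the number of simple graphs
with vertex set $\{1,\dots,n\}$ that can be embedded in $S$. McDiarmid
\cite{McD} proved that the exponential growth rate $\gamma$ does not depend
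on $S$. Chapuy, Fusy, Gim\'enez, Mohar and Noy \cite{CFGMN}, and
independently Bender and Gao \cite{BG} for orientable surfaces, then showed
that
$$
a_n^S\sim c_S\, n^{-5\chi(S)/4-1}\gamma^n n!,
$$
where $\chi(S)$ is the Euler characteristic.

These results are purely asymptotic. As stressed in \cite{CFGMN}, the
counting series is only bounded from above and below, because a 3-connected
graph no longer has a unique embedding. Graphs of small face-width can have
arbitrarily many embeddings (consider M\"obius ladders in the projective
plane), and the proofs discard them as an error term. To our knowledge no
exact description of the series, and no polynomial-time counting algorithm,
has been found even for the torus or the projective plane. The closest
results concern the subclasses with no $K_{3,3}$-subdivision \cite{GLL}.

In this paper we show that there is an exact solution on every surface. Let
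$a^S_{n,m}$ count the graphs as above that have $m$ edges, and let
$$
G_S(x,y)=\sum_{n,m}a^S_{n,m}\,y^m\frac{x^n}{n!}.
$$

\begin{theorem}\label{theo:main}
For every surface $S$, orientable or not, there is a non-zero polynomial
$\Psi$ with integer coefficients such that
$$
\Psi\bigl(x,y,G_S,\partial_xG_S,\dots,\partial_x^{\,r}G_S\bigr)=0 .
$$
The series $G_S(x,1)$ also satisfies an algebraic differential equation. The
same holds for the series of connected and of 2-connected graphs embeddable
in $S$.
\end{theorem}

\begin{corollary}\label{coro:compute}
For every surface $S$, the numbers $a_1^S,\dots,a_n^S$ can be computed with
$O(n^2)$ arithmetic operations on integers of $O(n\log n)$ bits.
\end{corollary}

The proof also covers a second family of classes.

\begin{theorem}\label{theo:tw}
The conclusions of Theorem~\ref{theo:main} and Corollary~\ref{coro:compute}
hold for every class of graphs of bounded tree-width that is definable in
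monadic second-order logic. In particular they hold for every minor-closed
class that excludes a planar graph.
\end{theorem}

This includes the graphs of tree-width at most $k$, for which bounds were
given in \cite{BNS}. The equations produced by our proofs are far too large
to be written down, even for the torus, and we do not derive the asymptotic
formula from them.

The proof has three ingredients. The first is topological. We never choose
an embedding, nor count embeddings. Instead we divide a graph canonically
into a \emph{zone}, made of faces common to all its embeddings in a smallest
surface, and a \emph{frame}, which we treat as an abstract graph. That faces
far from short non-contractible curves are rigid is a familiar principle
from the theory of graph minors \cite{Tho,MT}.

The second ingredient is map enumeration. We explore the zone to a bounded
distance, as in Budd's peeling process \cite{Budd}. After a substitution
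taken from \cite{BGRW,CFGMN} and an inclusion--exclusion over short
non-contractible curves, the unexplored \emph{holes} are filled by arbitrary
maps, whose series are algebraic.

The third ingredient is a general theorem: definable classes of structures
of bounded width, with holes weighted in this way, have differentially
algebraic series. Its proof combines pointing with canonical minimum
separators, an idea from graph canonization \cite{LPPS,ES}, and with the
linear decomposition of vortices of Robertson and Seymour \cite{RS9}.

Section~\ref{sec:tools} contains the algebraic and logical tools and this
general theorem. Section~\ref{sec:maps} deals with maps and their
exploration. Theorem~\ref{theo:main} is proved in Section~\ref{sec:graphs},
for orientable and non-orientable surfaces together, and
Corollary~\ref{coro:compute} in Section~\ref{sec:compute}.

\section{Differentially algebraic series}\label{sec:tools}

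\subsection{Series}

Our series lie in $\QQ[[x,y]]$, whose maximal ideal is denoted by $\mm$. A
prime denotes differentiation with respect to $x$, and $K=\QQ((y))$. A series
$f$ is \emph{D-algebraic} if $K(x,f,f',f'',\dots)$ has finite transcendence
degree over $K$. This property is preserved by algebraic operations,
differentiation, integration, exponentials and logarithms, and by composition
and inversion in the variable $x$.

Suppose that each $[x^n]f$ is a polynomial in $y$. A differential equation
for $f$ is a linear dependence between finitely many monomials in
$x,f,f',\dots$, so it can be taken with coefficients in $\mathbb{Z}[y]$.
After dividing by a power of $y-1$ we can also set $y=1$. Thus for
Theorem~\ref{theo:main} it is enough to show that the series involved are
D-algebraic.

A series in several variables is \emph{D-finite} if its partial derivatives
span a finite-dimensional space over the rational functions. Algebraic series
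are D-finite, and D-finiteness is preserved by products, integration, and
Hadamard products in any subset of the variables \cite{Lip}. The partial
derivatives of a D-finite series generate a ring of finite transcendence
degree. So do their values under any substitution, since a homomorphism
cannot increase the transcendence degree.

\subsection{Definability}

\emph{Definable} means definable in monadic second-order logic. Vertices and
edges of graphs are both elements. The \emph{type} of rank $q$ of a structure
with finitely many distinguished elements is the set of sentences of
quantifier rank at most $q$ that it satisfies. We use the following standard
facts; see \cite{CE}.

\begin{itemize}
\item[(L1)] There are finitely many types of rank $q$. If structures are glued
along distinguished elements, the type of the result is determined by the
types of the parts. When many parts are glued along the same elements, their
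multiplicities matter only up to a threshold. When parts are glued in a row,
the words of types whose gluing satisfies a given sentence form a regular
language.
\item[(L2)] Suppose that $J^*$ is built from $J$ by taking boundedly many
copies of each element and defining the relations by formulas, possibly with
set parameters. Then a definable property of $J^*$ is a definable property of
$J$ and the parameters.
\item[(L3)] Embeddability in a fixed surface is definable, since there are
finitely many excluded minors \cite{RS8}. For a map given together with its
corners, it is definable whether its surface, or a subsurface, is of a given
homeomorphism type. (The Euler genus is the number of edges left over by a
spanning tree and a disjoint dual spanning tree.) In particular it is
definable whether a curve of bounded length bounds a disc.
\end{itemize}

\subsection{Structures with holes}

Fix a finite signature of unary and binary relations, and call two elements
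\emph{adjacent} if they are related. In a \emph{structure with holes}, each
element either is \emph{plain} or belongs to a \emph{hole}. A hole has a
\emph{kind} $\kappa$, taken from a finite list, and consists of a
\emph{centre} and $b(\kappa)\ge0$ numbered directed cycles of \emph{rim}
elements. The centre is adjacent exactly to the rim elements. A rim element
is adjacent to the centre, to its neighbours on its cycle, and to at most two
plain elements.

Let $\Gamma(J)$ be the adjacency graph of $J$ with each hole contracted to a
vertex. Its vertices are called \emph{atoms}. A \emph{link} between two
disjoint arcs of rim cycles is a path from one to the other whose inner
vertices are plain elements, or holes containing neither arc. We say that $J$
has \emph{width at most $w$} if $\Gamma(J)$ has tree-width at most $w$ and,
for any two disjoint arcs, some set of at most $w$ plain elements meets all
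links between them.

Each plain element has one of finitely many colours, and each colour has a
D-algebraic weight in $\mm$. A hole of kind $\kappa$ whose cycles have
lengths $\ell=(\ell_1,\dots,\ell_b)$ has weight $W^\kappa_\ell(x,U)\in\mm$.
Here $U\in\mm$ is D-algebraic, the series $\sum_\ell W^\kappa_\ell(x,u)z^\ell$
is D-finite, and the order of $W^\kappa_\ell$ tends to infinity with
$\ell_1+\dots+\ell_b$. The product of all these weights is $\wt(J)$.

\begin{theorem}[Structures of bounded width]\label{theo:holes}
If $\cJ$ is a definable class of structures with holes, all of width at most
$w$, then $\sum_{J\in\cJ}\wt(J)/|\Aut J|$ is D-algebraic.
\end{theorem}

\begin{proof}
Let $b_0=\max_\kappa b(\kappa)$, and put
$$
d=w(w+2)^2b_0^2,\qquad s=2d+w+4,\qquad k=4s+3w+3 .
$$
A \emph{piece} is a structure with at most $k$ numbered plain elements, its
\emph{terminals}, such that the other atoms induce a non-empty connected
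graph, each terminal is adjacent to one of them, and no relation involves
terminals only. Terminals have no weight and are fixed by automorphisms.

Fix a large rank $q$. A type is \emph{useful} if some piece of that type
occurs in a member of $\cJ$, meeting the rest only in its terminals. By (L1)
every piece of a useful type occurs in this way, and so has width at most
$w$. For a useful type $\tau$, let $A_\tau\in\mm$ be the sum of
$\wt/|\Aut|$ over the pieces of type $\tau$.

The derivative $A_\tau'$ counts pieces with a marked non-terminal atom $a$,
whose weight is differentiated. We decompose such a piece.

\medskip\noindent\emph{The bag.}
Let $Z$ be the set of terminals. If $|Z|<3(s+w+1)$, let $X=\emptyset$.
Otherwise, by the bound on the tree-width, removing at most $w+1$ atoms
divides the remaining terminals into two separated groups of size at most
$2|Z|/3$. Hence there are disjoint sets $Z_1,Z_2\subset Z$ of size $s$ which,
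once the other terminals are deleted, can be separated by at most $w+1$
non-terminal atoms. Take the lexicographically first such pair, and let $X$
be the unique minimum separator closest to $Z_1$. The \emph{bag} is
$Z\cup X\cup\{a\}$.

\medskip\noindent\emph{The beads.}
The bag contains at most $w+2$ holes. Order them uniformly at random, and
choose a uniformly random starting point on each of their cycles. This lists
their rim elements as $r_1,\dots,r_N$. Let $H$ be obtained from $\Gamma$ by
deleting the bag and putting back the $r_i$, joined only to their plain
neighbours outside the bag.

For $1\le i\le N$, consider the separations $(V,V')$ of $H$ such that
$V\cap V'$ consists of plain elements, $r_1,\dots,r_i\in V$ and
$r_{i+1},\dots,r_N\in V'$. Each of these two lists is a union of at most
$(w+2)b_0$ arcs, so the minimum order is at most $d$. By submodularity, among
the separations of minimum order there is one, $(V_i,V_i')$, with $V_i$
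smallest and $V_i'$ largest. Submodularity also gives $V_i\subset V_j$ and
$V_i'\supset V_j'$ for $i<j$. Indeed, $(V_i\cap V_j,V'_i\cup V'_j)$ is
admissible for $i$ and $(V_i\cup V_j,V'_i\cap V'_j)$ is admissible for $j$, so
both have minimum order.

Put $V_0'=V_{N+1}=V(H)$, $S_i=V_i\cap V_i'$ and $S_0=S_{N+1}=\emptyset$. For
$1\le i\le N+1$, the $i$th \emph{bead} is $V_i\cap V'_{i-1}$. Its
\emph{special} elements are $r_i$, the neighbours of $r_i$, and the elements
of $S_{i-1}\cup S_i$. We number at random the non-terminal plain elements of
the bag, each set $S_i$, and the neighbours of each $r_i$.

Consider a component of a bead minus its special elements. Its neighbours in
the original piece are all plain, and at most $s$ of them lie outside $Z$. If
$|Z|\ge3(s+w+1)$, the component has no neighbour in one of $Z_1$, $Z_2$. In
both cases it has at most $k$ neighbours. With these as terminals, it is a
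piece of useful type.

\medskip\noindent\emph{The equation.}
Associate a letter with each bead. It records the special elements, their
colours, their relations with each other and with the bag, and the rim cycle
containing $r_i$. It also records the truncated multiplicities of the types
of pieces attached to each set of elements. There are finitely many letters.

We assign each element and each relation to the first bead that contains it,
and include the probabilities of the random numberings in the weights. The
total weight $\Lambda$ of the beads with a given letter is then a polynomial
in the plain weights, the $A_\sigma$ and the $e^{A_\sigma}$. This is because
a multiset of pieces of type $\sigma$ contributes $A_\sigma^j/j!$ if it has
exactly $j$ members, and $e^{A_\sigma}-\sum_{i<j}A_\sigma^i/i!$ if it has at
least $j$.

Glue a sequence of beads to a bag, and record by a new relation which
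elements belong to the bead of $r_i$. The statement that the bag and the
beads are those produced by our procedure is expressed by a sentence whose
rank does not depend on $q$. We take $q$ larger than this rank. By (L1), for
each of the finitely many configurations of the bag, the words that arise
from pieces of type $\tau$ form a regular language.

Let $\rho_\ell(t)$ be the sum of the monomials of those words in which the
rim cycles of the bag have lengths $\ell$, with one variable for each letter.
The series $\sum_\ell\rho_\ell(t)z^\ell$ is rational. Let $W_\ell(x,u)$ be
the product of the weights of the holes in the bag. If $a$ is a hole, its
weight is replaced by $\partial_xW^\kappa$ or by $\partial_uW^\kappa$, the
second term carrying a factor $U'$. By closure under Hadamard products,
$$
\Phi(x,u,t)=\sum_\ell \frac{W_\ell(x,u)\,\rho_\ell(t)}{\prod_j\ell_j}
$$
is D-finite. (The degrees in $t$ determine $\ell$, so the variables $z$ can
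be absorbed into $t$.) It belongs to $\QQ[t][[x,u]]$, and we can therefore
substitute $U$ for $u$ and the series $\Lambda$ for $t$. The probabilities of
all our random choices add up to one, so we obtain a finite sum
\begin{equation}\label{eq:ode}
A_\tau'=\sum_\beta p_\beta\,\Phi_\beta(x,U,\Lambda),
\end{equation}
where each $p_\beta$ is a polynomial in the plain weights, their derivatives
and $U'$.

Consider the field generated over $K$ by $x$, all derivatives of $U$ and of
the plain weights, the $A_\tau$, the $e^{A_\tau}$, and the values at
$(x,U,\Lambda)$ of all partial derivatives of the $\Phi_\beta$. It has finite
transcendence degree, and by \eqref{eq:ode} and the chain rule it is closed
under differentiation. So all its elements are D-algebraic. Finally, a member
of $\cJ$ is a multiset of pieces without terminals. By (L1) the series of
$\cJ$ is a polynomial in the $A_\tau$ and the $e^{A_\tau}$.
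\end{proof}

Taking no holes, and weights $x$ for vertices and $y$ for edges, we obtain
the differential equations of Theorem~\ref{theo:tw}. A minor-closed class
that excludes a planar graph has bounded tree-width and finitely many
excluded minors \cite{RS5}, so it is covered.

\section{Maps with holes}\label{sec:maps}

From now on we fix a bound $g$ on the Euler genus, and set
$$
\nu=5g+5,\qquad L=2\nu+1,\qquad R=100L .
$$

\subsection{Nooses and cores}

Maps may have loops and multiple edges. They are drawn on compact surfaces,
possibly disconnected, whose boundary is a union of disjoint cycles of the
map. The \emph{distance} between two vertices is the least number of faces in
a chain leading from one to the other, where consecutive faces share a
vertex.

A \emph{noose} is a simple closed curve that meets the map only in vertices
and crosses each face at most once. Its \emph{length} is its number of
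vertices, and it is \emph{essential} if it does not bound a disc. A
non-contractible closed walk through $\ell$ faces contains an essential noose
of length at most $\ell$. A vertex is \emph{thin} if it lies on an essential
noose of length at most $L$. It is \emph{$t$-free} if no boundary vertex and
no essential noose of length at most $t$ lies within distance $t$ of it.

We use two elementary facts.

\begin{itemize}
\item[(N1)] Unless its component is a sphere, an $L$-free vertex $v$ is
surrounded by $\nu$ disjoint nested cycles, which bound discs and lie within
distance $\nu$ of $v$. Indeed, the union of the faces within distance $\nu$
lifts injectively to the universal cover, and one takes the outer boundaries
of the successive layers; see \cite[Section 5.5]{MT}.
\item[(N2)] In a closed surface, suppose that a noose of length at most $L$
bounds a disc containing a vertex that is not $t$-free. Then no vertex of the
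noose is $(t+L)$-free, because an essential noose cannot lie inside the disc.
\end{itemize}

A map is \emph{irreducible} if each disc bounded by a noose of length one
contains no edge, and each disc bounded by a noose of length two contains at
most one edge. Let $P$ be a map with no spherical component and no essential
noose of length at most four. Then $P$ arises in a unique way from an
irreducible map with the same boundary, its \emph{core}, by inserting rooted
planar maps in corners and replacing interior edges by planar maps with two
poles. Conversely, all such insertions are allowed.

This is the extraction of the near-irreducible core of
\cite{BGRW} and \cite[Section 3.2]{CFGMN}. One empties the maximal discs
bounded by nooses of length one, and then those bounded by nooses of length
two. If two such discs overlap, their union is again such a disc, since it
contains no essential curve. The argument is local, so a boundary does not
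affect it.

Let $x$ mark new vertices and $u$ mark edges. The series $c(x,u)=1+O(u)$ of
insertions in a corner and $h(x,u)=u+O(u^2)$ of replacements of an edge are
algebraic \cite[Section 3]{CFGMN}. A core with $e$ interior edges and $e'$
boundary edges has $2e+e'$ corners. So the maps with this core contribute the
factor
\begin{equation}\label{eq:core}
(hc^2)^{e}\,c^{\,e'} .
\end{equation}

\subsection{Exploration}\label{sec:explore}

Let $F$ be a set of interior vertices of a map $P$. The \emph{seeds} are the
vertices of $F$ and the boundary vertices. A vertex is \emph{near} if it is
at distance less than $R$ from a seed, and \emph{far} otherwise.

Take a component, having at least one edge, of the subgraph induced by the
far vertices. Add the faces all of whose vertices belong to it. We call the
result a \emph{filling}. It is a connected map with some distinguished
numbered faces, one for each boundary walk. Cutting $P$ along these walks
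and removing all fillings leaves the \emph{explored part} $E(P,F)$, in which
each filling is replaced by a \emph{hole}. The hole has one rim edge for each
step of the walks. Its \emph{kind} is the homeomorphism type of a regular
neighbourhood of the filling. For orientable kinds we also record which
directions of the rim cycles are compatible. A closed component without seeds
is a hole with no rim.

The vertices on the rims are regarded as belonging to the fillings. If we
glue into each hole any filling of the right kind and with the right boundary
lengths, we obtain a map with the same explored part. Indeed, a path from a
seed has length at least $R$ by the time it reaches a rim, so the near
vertices do not change. Hence the maps with a given explored part correspond
to independent and arbitrary choices of fillings.

On every connected surface, the series of maps with $b\ge1$ numbered rooted
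faces, counted by vertices, edges and the degrees of these faces, is
algebraic. This is the solution of Tutte's equations by the kernel method
\cite{BC,BCR,AG}. For $b=0$, the series of maps weighted by $1/|\Aut|$ is an
integral of an algebraic series. Thus the series $W^\kappa_\ell(x,u)$ of
fillings satisfy the hypotheses of Section~\ref{sec:tools}.

We call a kind \emph{small} if its Euler characteristic is at least $2-g$.
There are finitely many small kinds. For each of them other than the disc,
fix a map $T_\kappa$ of that kind whose boundary cycles have length $L+1$ and
which has no essential noose of length at most $L$.

A \emph{standard filling} of a hole of small kind is built as follows. On
each rim cycle, of length $\ell_i$, glue a cylinder of $\ell_i\times L$
quadrangles. If the hole is a disc, close the cylinder with one face.
Otherwise divide the free end of each cylinder into $L+1$ paths, all
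non-trivial if $\ell_i>L$, and join the $j$th path by a face to the $j$th
edge of the corresponding boundary cycle of $T_\kappa$. This construction is
of the form (L2).

\begin{lemma}[Standard fillings]\label{lem:standard}
Let $F$ be the set of thin interior vertices of $P$, and suppose that the
holes of $E(P,F)$ are of small kinds. Let $P^*$ be obtained by giving each
hole a standard filling. Then every essential noose of $P^*$ of length at
most $L$ lies within distance $R/4$ of the seeds.
\end{lemma}

\begin{proof}
We first show that $\ell_i>L$ for every hole that is not a disc. A rim cycle
of length at most $L$ is contractible in $P$, as there are no thin vertices
close to it. It therefore bounds a disc, and this disc is not on the side of
the hole. So the disc contains a near vertex, and with it a seed, because a
shortest path to a seed avoids the holes. This seed is not a boundary vertex,
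so it is thin. Its essential noose avoids the holes too, and hence lies in
the disc, a contradiction.

Now let $\gamma$ be a noose of $P^*$ of length at most $L$, with a vertex at
distance more than $R/4$ from the seeds. If $\gamma$ meets the explored part,
it cannot reach the far end of a cylinder. Projecting the cylinders onto the
rims gives a homotopic closed walk that is no longer than $\gamma$. This walk
also exists in $P$, and it avoids the seeds, so it is contractible.

Otherwise $\gamma$ lies inside a filling. Either this filling is a disc, or
$\gamma$ projects onto a homotopic closed walk of $T_\kappa$ that is no longer
than $\gamma$. In both cases $\gamma$ is contractible.
\end{proof}

\subsection{A criterion for bounded width}

In the next lemma the kinds are not restricted in advance.

\begin{lemma}[Bounded width]\label{lem:width}
Let $J$ be a structure with holes in which every rim cycle has a plain
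neighbour. Suppose that its adjacency graph is drawn in a closed surface
$\Sigma$ of Euler genus at most $g$. Suppose that the holes are drawn in
disjoint connected subsurfaces, which are bounded by the rim cycles and
contain no plain element.

Assume that every plain element lies on a non-contractible closed curve that
avoids these subsurfaces and meets the drawing in at most $r$ points, all of
them plain elements. Then the subsurfaces have Euler characteristic at least
$2-g$, and the width of $J$ is bounded in terms of $g$ and $r$.
\end{lemma}

\begin{proof}
Each component of the complement of a hole contains a plain element together
with its curve. So it is not a disc, and its Euler characteristic is at most
zero. This gives the first assertion.

The graph $\Gamma(J)$ is drawn in $\Sigma$. If its tree-width is large, it
contains a large wall \cite{RS5}, and hence a large wall drawn in a disc
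\cite{Tho}. Holes are pairwise non-adjacent, so there is a plain element
surrounded by more than $r$ disjoint cycles within a disc. Its curve has to
leave the disc and so meets all these cycles, which is impossible.

Consider now two disjoint arcs, and suppose that no small set of plain
elements meets all their links. By Menger's theorem there are many links that
share no plain element. We uncross them and pull them apart inside the holes
through which they pass, and we contract the two arcs to points. This gives
many internally disjoint curves between two points of $\Sigma$. By Euler's
formula, all but $O(g)$ of the regions that they delimit are digons. So
$2r+3$ of the curves lie side by side in a disc. The middle one contains a
plain element. The curve through this element has to leave the disc while
avoiding both arcs, so it meets more than $r$ plain elements. This is again a
contradiction.
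\end{proof}

\section{Counting graphs of fixed genus exactly}\label{sec:graphs}

\subsection{Reduced graphs}

The \emph{genus type} of a graph is the set of surfaces of Euler genus at
most $g$ in which it embeds. We fix a non-empty genus type $\gt$ that does
not contain the sphere, and a surface $\Sigma\in\gt$ of least Euler genus.

A \emph{planar network} is a graph with two poles that is 2-connected and
planar, or a single edge, once the poles are joined. Let $D(x,y)$ count
planar networks by non-pole vertices and by edges, and let $B_0(x,y)$ count
2-connected planar graphs, including $K_2$. The explicit equations in
\cite{BGW,GN} show that both series are D-algebraic.

A 2-connected non-planar simple graph is \emph{reduced} if every planar
network that it contains, meeting the rest only in its poles, is a single
edge. In particular its minimum degree is at least three.

Every 2-connected non-planar graph arises in a unique way from a reduced
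graph by substituting planar networks for edges. To see this, take the
smallest subtree of Tutte's decomposition tree \cite{Tutte} that contains all
non-planar 3-connected components. Replace each branch hanging from it by an
edge, and merge such edges when they are parallel, or consecutive in a
polygon. The substitution does not change the genus type. Hence, if $T_\gt$
and $B_\gt$ count the reduced and the 2-connected graphs of genus type $\gt$,
then
\begin{equation}\label{eq:BT}
B_\gt(x,y)=T_\gt(x,D(x,y)).
\end{equation}
Our goal in Sections~\ref{sec:zone}--\ref{sec:incl} is to show that this
series is D-algebraic.

\subsection{Sure faces, the zone and the frame}\label{sec:zone}

A \emph{patch} of a graph $G$ is a subgraph $\Delta$ drawn in a closed disc
and bounded by a cycle, with two properties. First, all edges of $G$ at
interior vertices belong to $\Delta$. Second, the graph $\Delta^+$ obtained
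by joining a new vertex to the boundary is simple and 3-connected.

In an embedded reduced graph, every disc bounded by a cycle is a patch. The
same holds in the interior of an irreducible map. The faces of a patch are
induced non-separating cycles of $\Delta^+$. We recall that an induced
non-separating cycle of a connected graph is facial in every planar
embedding.

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $G$ be a connected graph that embeds in a surface $\Sigma'$ of Euler
genus at most $g$, but in no proper connected summand of $\Sigma'$. Suppose
that $v$ is surrounded by $\nu$ disjoint cycles in a patch $\Delta$. Then in
every embedding of $G$ in $\Sigma'$, the faces at $v$ are those of $\Delta$.
\end{lemma}

\begin{proof}
Take an embedding $\Pi$ in $\Sigma'$. It is cellular, by minimality. Divide
the cycles into $g+1$ groups of five consecutive ones, and for each group
consider the part of $\Delta$ between its first and fifth cycles. These
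subgraphs are connected and disjoint, so the Euler genera of their induced
embeddings add up to at most $g$. Hence one of them, say $A$, is embedded by
$\Pi$ in a planar way. Let $C$ be its third cycle.

A face $f$ of $\Delta$ that meets $C$ avoids the first and fifth cycles. As
$\Delta^+-f$ is connected, so is $A-f$. Thus $f$ is facial in the induced
embedding of $A$. All edges of $G$ at vertices of $f$ belong to $A$, so $f$ is
a face of $\Pi$.

It follows that $C$ is two-sided, with the edges inside $C$ on one side and
all other edges on the other side. Therefore the part of $\Delta$ inside $C$
fills a subsurface bounded by $C$. Redrawing this part in a disc gives an
embedding in a summand of $\Sigma'$, so the subsurface is already a disc. By
3-connectivity its faces are those of $\Delta$.
\end{proof}

Let $G$ be a reduced graph of genus type $\gt$. In what follows, its
embeddings are embeddings in $\Sigma$. A cycle $f$ of $G$ is \emph{sure} if
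it has two consecutive edges $e,e'$, meeting at a vertex $v$, such that:
\begin{itemize}
\item[(i)] exactly two edges can be next to $e$ around $v$ in some embedding,
and $e'$ is one of them;
\item[(ii)] every edge that lies on a common face with $e$ and $e'$ in some
embedding belongs to $f$.
\end{itemize}
By (i), the edges $e$ and $e'$ form a corner in every embedding. By (ii), the
face at this corner uses only edges of $f$. As the minimum degree is at least
three, this face is bounded by $f$. So sure cycles are faces of every
embedding. Conversely, by (N1) and Lemma~\ref{lem:rigid}, if a vertex is
$L$-free in some embedding, then all faces at it are sure.

Being sure is definable. Indeed, $e$ and $e'$ can be next to each other if
and only if we obtain a graph embeddable in $\Sigma$ by moving them to a new
vertex adjacent to $v$. Three edges can lie on a common face if and only if
we obtain such a graph by joining a new vertex to their midpoints. Now apply
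(L2) and (L3).

Gluing the sure faces along their common edges gives a map $Q_0$, in general
with boundary. Call a vertex of $G$ \emph{bad} if it lies on an essential
noose of $Q_0$ of length at most four. The \emph{zone} of $G$ is the map $Q$
obtained by gluing, along their common edges, the sure faces with no bad
vertex. The \emph{frame} $Y$ is the subgraph formed by the edges that are not
interior edges of $Q$. Both depend only on the graph $G$, and either may be
empty.

\begin{lemma}[The zone]\label{lem:zone}
The zone is irreducible and has no essential noose of length at most four. In
any embedding of $G$, no vertex of the frame is $2L$-free.
\end{lemma}

\begin{proof}
Irreducibility holds because $G$ is reduced. A noose $\gamma$ of $Q$ of
length at most four avoids the bad vertices. So in $Q_0$ it is a union of
nooses that bound discs. A bad vertex cannot lie in one of these discs: its
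essential noose would cross $\gamma$ in a vertex or a face, and the faces
crossed by $\gamma$ have no bad vertex. Hence the discs lie in $Q$, and
$\gamma$ is not essential.

A vertex $v$ of the frame lies on a face outside the zone. If this face is
not sure, then $v$ is not $L$-free. Otherwise the face meets an essential
noose of $Q_0$ of length at most four. In $\Sigma$, this noose is essential,
or passes through a vertex of a face that is not sure, or bounds a disc
containing such a face. In each case, arguing as in (N2), some essential
noose of length at most $L$ lies within distance $L+5$ of $v$.
\end{proof}

\subsection{Assemblies}

An \emph{assembly} $(Y,P)$ consists of a graph $Y$ and a map $P$ whose
boundary vertices are identified with vertices of $Y$, and whose boundary
edges are identified with distinct edges of $Y$. Their union is a multigraph
$G(Y,P)$.

The assembly is \emph{valid} if $P$ has no spherical component and no
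essential noose of length at most four, and its core $Q$ has the following
property: $G(Y,Q)$ is a reduced graph of genus type $\gt$, with zone $Q$ and
frame $Y$. By (L2), (L3) and the previous section, validity is a definable
property of the assembly.

Let $U\in\mm$ be the solution of $h(x,U)\,c(x,U)^2=D(x,y)$. It is D-algebraic.
We give weight $x$ to each vertex and $U$ to each interior edge of $P$. An
edge of $Y$ has weight $D/c(x,U)$ if it is a boundary edge of $P$, and weight
$D$ otherwise. By \eqref{eq:core}, \eqref{eq:BT} and Lemma~\ref{lem:zone},
\begin{equation}\label{eq:valid}
B_\gt(x,y)=\sum_{(Y,P)\ \mathrm{valid}}\frac{\wt(Y,P)}{|\Aut(Y,P)|}.
\end{equation}

We write $E(Y,P,F)$ for the explored part $E(P,F)$ together with $Y$.

\begin{lemma}[Replacement]\label{lem:replace}
Suppose that $E(Y,P_1,F)=E(Y,P_2,F)$, where $F$ consists of thin vertices.
Suppose also that, in both maps, every essential noose of length at most $L$
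lies within distance $R/4$ of the seeds. If $(Y,P_1)$ is valid, then so is
$(Y,P_2)$.
\end{lemma}

\begin{proof}
There is a homeomorphism from $P_1$ to $P_2$ that fixes the explored part. So
a short noose close to the seeds is essential in both maps or in neither, and
$P_2$ has a core. For the same reason the cores $Q_1$ and $Q_2$ coincide up
to distance $R-5$ from the seeds, and their remaining parts are homeomorphic.
Thus $G_2=G(Y,Q_2)$ is obtained from $G_1=G(Y,Q_1)$ by redrawing some
subsurfaces at distance at least $R-6$ from the seeds.

Call a vertex of $Q_i$ \emph{remote} if its distance to the seeds is at least
$R/2$. A remote vertex is $L$-free, so by (N1) it is surrounded by $\nu$
disjoint cycles in a patch of $G_i$. This patch contains no seed, as seeds
are thin or on the boundary. So the patch of a vertex in a redrawn part
contains only remote vertices.

\medskip\noindent{\bf Claim A.} The graph $G_2$ has genus type $\gt$. The
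embeddings of $G_1$ and $G_2$ in $\Sigma$ are in a bijection that preserves
the faces at non-remote vertices.

\medskip\noindent\emph{Proof of the claim.}
Suppose that $G_i$ embeds in a surface of Euler genus at most $g$, and take a
minimal connected summand in which it embeds. By Lemma~\ref{lem:rigid}, in
every embedding in this summand the faces at remote vertices are those of
$Q_i$. So the redrawing can be carried out inside the embedding, and it gives
an embedding of the other graph. This proves both assertions. \qedclaim

\noindent{\bf Claim B.} The graph $G_2$ is reduced.

\medskip\noindent\emph{Proof of the claim.}
Patches are 3-connected once an apex is added. So no remote vertex is
incident with a loop or a multiple edge, and none belongs to a minimal
separating set of size at most two. Hence $G_1$ and $G_2$ have the same such
sets, and each redrawn part lies entirely on one side of each of them. In
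particular $G_2$ is simple and 2-connected.

Suppose that one side $N$ of a separating pair $\{a,b\}$ of $G_2$ is a planar
network. The faces of the redrawn parts that lie in $N$ are induced
non-separating cycles of $N+ab$, so they are facial in a planar embedding of
it. Undoing the redrawing shows that the corresponding side in $G_1$ is a
planar network. This contradicts the fact that $G_1$ is reduced. \qedclaim

By Lemma~\ref{lem:rigid}, the sure cycles through remote vertices are exactly
the faces of $Q_i$ at these vertices. By Claim~A, any other cycle is sure in
$G_1$ if and only if it is sure in $G_2$. No remote vertex is bad, and the
other vertices are bad in both graphs or in neither. Hence the zone of $G_2$
is $Q_2$, and its frame is $Y$.
\end{proof}

\subsection{Inclusion--exclusion over thin vertices}\label{sec:incl}

We regard $E(Y,P,F)$ as a structure with holes. Its plain elements are the
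vertices and edges of $Y$ and of the explored part, except for those on the
rims. Its rim elements are the rim edges. The relations record incidences
and corners.

To record corners by binary relations between edges, we direct each edge of
the explored part and number the two sides of each interior edge. We also
direct and number the rim cycles. This is done in all possible ways, and the
weights are divided by the corresponding constants. A hole has weight
$W^\kappa_\ell(x,U)$, up to such a constant.

For a set $F$ of interior vertices, let $\varphi(Y,P,F)=1$ if the holes of
$E(Y,P,F)$ are of small kinds and some choice of standard fillings turns it
into a valid assembly. Otherwise let $\varphi(Y,P,F)=0$. This value depends
only on $E(Y,P,F)$. Let $\Theta(P)$ be the set of thin interior vertices of
$P$.

\begin{lemma}\label{lem:bounded}
Suppose that $(Y,P)$ is valid, or that $\varphi(Y,P,F_0)=1$ for some $F_0$.
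Then for every $F\subset\Theta(P)$, the holes of $E(Y,P,F)$ are of small
kinds, and its width is bounded in terms of $g$.
\end{lemma}

\begin{proof}
In both cases there is a valid assembly $(Y,P^*)$ such that $P^*$ is
homeomorphic to $P$ and agrees with it up to distance $R-1$ from the
boundary. Embed the corresponding reduced graph in $\Sigma$, and redraw its
zone as $P$. This gives an embedding of $G(Y,P)$ in $\Sigma$. By
Lemma~\ref{lem:zone}, no vertex of $Y$ is $2L$-free in it.

A vertex of $F$ lies on an essential noose of $P$ of length at most $L$. In
$\Sigma$, this noose is essential, or passes through a vertex of $Y$, or
bounds a disc containing a vertex of $Y$. By (N2), no seed is $3L$-free.

Join a near vertex to a closest seed, and then to a short essential noose.
This shows that every near vertex, and every vertex of $Y$, lies on a
non-contractible closed walk through at most $3R$ faces, all of whose
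vertices are near or in $Y$.

Now draw the adjacency graph of $E(Y,P,F)$ in $\Sigma$. Incidences are drawn
along the edges, and each corner is drawn as an arc inside its face. We route
the closed walks so that they enter and leave each vertex through incident
edges. Every other plain element is adjacent to a near vertex or within two
steps of one, and is reached by a short detour. The hypotheses of
Lemma~\ref{lem:width} then hold with $r=O(R)$.
\end{proof}

\begin{lemma}[2-connected graphs of a given genus type]\label{lem:B}
The series $B_\gt(x,y)$ is D-algebraic.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:standard}, \ref{lem:replace} and \ref{lem:bounded}, an
assembly is valid if and only if $\varphi(Y,P,\Theta(P))=1$. Moreover,
$$
\varphi(Y,P,\Theta(P))=\sum_{F_0\subset F\subset\Theta(P)}
(-1)^{|F\setminus F_0|}\,\varphi(Y,P,F_0),
$$
since for fixed $F_0\ne\Theta(P)$ the sum over $F$ vanishes. We substitute
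this identity in \eqref{eq:valid}.

Let $\cJ$ be the class of structures $E(Y,P,F)$, with a coloured subset
$F_0\subset F$, such that $F\subset\Theta(P)$ and $\varphi(Y,P,F_0)=1$. Both
conditions depend only on the explored part. For the first, this is because
the short nooses through $F$ lie in the explored part, and the kinds of the
holes determine which of them are essential. For the second, it is because
$E(Y,P,F)$ determines $E(Y,P,F_0)$.

So for a given member of $\cJ$, we sum over completely arbitrary fillings of
its holes. By Section~\ref{sec:explore}, this sum is the product of the
weights of the holes. If we give weight $-x$ to the vertices of
$F\setminus F_0$, we obtain
$$
B_\gt(x,y)=\sum_{J\in\cJ}\frac{\wt(J)}{|\Aut J|}.
$$

By Lemma~\ref{lem:bounded}, the members of $\cJ$ have bounded width, and only
the finitely many small kinds occur.

It remains to see that $\cJ$ is definable. By (L2) and (L3), the conditions
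$F\subset\Theta(P)$ and $\varphi(Y,P,F_0)=1$ are definable properties of the
whole quadruple $(Y,P,F,F_0)$. So is the statement that a given substructure
is the explored part. These properties do not depend on the fillings, so they
can be tested after giving the holes of $J$ standard fillings. By (L2) they
are definable properties of $J$. Theorem~\ref{theo:holes} now applies.
\end{proof}

\subsection{Connected and arbitrary graphs}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The planar case is contained in \cite{GN}. Let $S$ have Euler genus $g\ge1$.
The series of 2-connected graphs embeddable in $S$ is
$B_0+\sum_{\gt\ni S}B_\gt$, where $\gt$ runs over non-planar genus types. It
is D-algebraic by Lemma~\ref{lem:B}.

Orientable genus and Euler genus are both additive over blocks
\cite{BHKY,SB}. A graph embeds in the non-orientable surface of Euler genus
$g$ if and only if its Euler genus is less than $g$, or equals $g$ and some
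block attains its own Euler genus on a non-orientable surface \cite{SB}. So
embeddability in $S$ depends only on the multiset of genus types of the
non-planar blocks, and only finitely many multisets are allowed.

Introduce a variable $q_\gt$ for each non-empty non-planar genus type, and let
$B=B_0+\sum_\gt q_\gt B_\gt$. The series $C$ of connected graphs with these
blocks is given by the classical equation
$$
xC'=x\exp\bigl(B'(xC',y)\bigr),
$$
and the series of all graphs with these blocks is $e^C$. For $q=0$, the
solution $xC'=f$ is the compositional inverse of $xe^{-B_0'}$, so it is
D-algebraic.

Expand the equation in the variables $q_\gt$. Each coefficient of $xC'$ is a
polynomial in $f$, in $1/(1-fB_0''(f,y))$, and in the derivatives of $B_0$
and the $B_\gt$ evaluated at $(f,y)$. So it is D-algebraic, and by
integration and exponentiation so is each coefficient of $C$ and of $e^C$.
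The series of connected and of arbitrary graphs embeddable in $S$ are finite
sums of these coefficients.
\end{proof}

\section{Computing the coefficients}\label{sec:compute}

We use a classical argument of Hurwitz; see \cite{DL}.

\begin{proof}[Proof of Corollary~\ref{coro:compute}]
Let $f=\sum f_nx^n=G_S(x,1)$. Choose an equation
$\Psi(x,f,\dots,f^{(r)})=0$ of least order, and of least degree in $f^{(r)}$.
Then the linearised operator $\sum_j(\partial\Psi/\partial f^{(j)})\,
\partial_x^{\,j}$, evaluated at $f$, is non-zero. So it maps $x^n$ to
$p(n)x^{n+\sigma}+O(x^{n+\sigma+1})$, for some integer $\sigma$ and some
non-zero polynomial $p$.

Let $f_{<n}$ be the truncation of $f$ before the term $x^n$, and expand
$\Psi$ around it. The quadratic terms have order at least $2n-2r$. Hence for
all large $n$,
$$
p(n)\,f_n=-[x^{n+\sigma}]\,\Psi\bigl(x,f_{<n},\dots,f_{<n}^{(r)}\bigr),
\qquad p(n)\neq0 .
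$$
The right-hand side involves a fixed number of products of series. Passing
from $n$ to $n+1$ changes only boundedly many of the required coefficients of
each product, and each costs $O(n)$ operations.

If we store every coefficient multiplied by the corresponding factorial, all
numbers are integers. They have $O(n\log n)$ bits, because graphs embeddable
in $S$ have $O(n)$ edges. The same argument applies to the classes of
Theorem~\ref{theo:tw}.
\end{proof}

\noindent\textbf{Remark.}
Theorem~\ref{theo:holes} makes no reference to surfaces. The structure theory
of graph minors describes every proper minor-closed class in terms of
surfaces, vortices and apex vertices, and the beads in our proof already
handle vortices. What we lack in this generality is a canonical zone in the
presence of apex vertices and of non-planar parts attached along three
vertices. Theorems~\ref{theo:main} and \ref{theo:tw} support the following
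conjecture, which we leave open.

\begin{conjecture}
The exponential generating function of every proper minor-closed class of
labelled graphs is differentially algebraic.
\end{conjecture}

\end{document}
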